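# Invariant copies of $L_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** If $G$ is a locally compact Abelian group, then every closed translation invariant subspace of $L_1(G)$ which is isomorphic to an $L_1$ space is complemented. This settles a problem of Bourgain. In contrast, every compact connected non-Abelian group carries an uncomplemented left invariant copy of $L_1$. We also show that neither $c_0$ nor $\ell_2$ has a finite resolution by $\mathcal L_1$ spaces.

## 0. Introduction.

In 1981 Bourgain [Bou] assembled, from finite dimensional pieces, a subspace of $L_1$ which is isomorphic to an $L_1$ space but is not complemented. He asked whether a translation invariant subspace of $L_1(G)$, with $G$ compact Abelian, can be isomorphic to $L_1$ without being complemented (see also the introduction of [KP]). The test case, which he attributed to Pisier, was the span of the Walsh functions other than the Rademacher functions. Kalton and Pełczyński [KP] ruled out this space, and every space whose spectrum is the complement of an infinite Sidon set, by showing that Grothendieck's theorem fails for them. Johnson [Joh] proved that these spaces fail Gordon–Lewis local unconditional structure (GL-*l.u.st.*). Both arguments start from a copy of $c_0$ in the quotient, which the Sidon set supplies. As far as we know, the problem for a general spectrum has remained open.

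We show in section 2 that there is no Abelian example. In fact, *an invariant subspace of $L_1(G)$ satisfies Grothendieck's theorem if and only if its spectrum belongs to the coset ring* (Theorem 2.1). The estimates do not depend on the group, so finite Abelian groups give no local example either (Theorem 2.3).

Commutativity is what matters here. In section 3 we prove that *a compact connected group $G$ is Abelian if and only if every left invariant copy of $L_1$ in $L_1(G)$ is complemented.* On $SO(3)$ an uncomplemented copy consists of all sums $f+g$, where $f$ and $g$ are integrable and right invariant under the rotations by $60^\circ$ about the first and the second coordinate axis, respectively.

In algebraic language, Bourgain's example is a nontrivial resolution of length one by $\mathcal L_1$ spaces, and [KP] and [Joh] show that $c_0$ has no such resolution. Wodzicki [Wod] expected the homological dimensions of most classical spaces to be infinite. The flat dimension of $\ell_2$ is known to be at least two, since $\operatorname{Ext}^2(\ell_2,\ell_2)\ne0$ [CCCFG]; see [CCG] for the state of the subject. In section 4 we show that *$c_0$ has infinite flat dimension, $\operatorname{Ext}^n(\ell_2,\ell_2)\neq0$ for all $n$, and every finite flat dimension occurs.*

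The main step is Proposition 2.5, a structure theorem for the quasi-Cohen sets of Kwapień and Pełczyński [KwP]. Such a set either lies in the coset ring, or Riesz products produce $\ell_\infty^n$'s in the corresponding quotient, and then [KP] applies. Several ideas in the proof have a history. Weak limits of characters and the use of an element of least norm come from the proofs in [IA] and [Hos] of Cohen's idempotent theorem [Coh]. Powers of the modulus of such a limit, and the extraction of Riesz products from it, are techniques of Host and Parreau [HP1], [HP2]. The closest statement we know is in [CHZZ]. It concerns the groups $\mathbb F_2^n$ and assumes an arithmetic connectivity condition, descended from [GS], on both a set and its complement.

## 1. Analytic preliminaries.

This section collects known and essentially known results. Scalars are complex.

For a Banach space $X$, let $\kappa(X)$ be the supremum of the 2-summing norms $\pi_2(u)$ of the contractions $u$ from $X$ into Hilbert spaces. By the closed graph theorem, $\kappa(X)<\infty$ if every operator from $X$ into $\ell_2$ is 2-summing. Grothendieck's theorem says that every operator from an $\mathcal L_1$ space into a Hilbert space is absolutely summing, and hence 2-summing [LP].

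**Fact 1.1** [KP]. *If $X$ is a closed subspace of $L=L_1(\mu)$ and $L/X$ contains $\ell_\infty^n$'s uniformly, then some operator from $X$ into a Hilbert space is not 2-summing.*

**Corollary 1.2.** *For each $C$ there is $N=N(C)$ so that if $X\subset L_1(\mu)$ and $\kappa(X)\le C$, then no subspace of $L_1(\mu)/X$ is 2-isomorphic to $\ell_\infty^N$.*

*Proof.* Otherwise take a counterexample $X_n\subset L_1(\mu_n)$ for each $n$, and form the $\ell_1$ sums $X\subset L$. Let $u$ be an operator from $X$ into a Hilbert space. By the extension property of 2-summing operators, $u|_{X_n}$ extends to $L_1(\mu_n)$ with norm at most $C\|u\|$. So $u$ extends to $L$ and is therefore 2-summing. This contradicts Fact 1.1. ∎

A short exact sequence $0\to X\to L\to Y\to0$ *locally splits* exactly when the canonical embedding $X\to X^{**}$ extends to $L$, or, equivalently, when the bidual sequence splits [Joh, Proposition 1.1 and Corollary 1.4]. If $L=L_1(\mu)$, this makes $X$ an $\mathcal L_1$ space [LR].

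Let $\Gamma$ be a discrete Abelian group, written multiplicatively. The algebra $B(\Gamma)$ consists of the functions $\varphi(\gamma)=\int\gamma\,d\mu$, where $\mu$ is a measure on the compact dual of $\Gamma$, with norm $\|\varphi\|_B=\|\mu\|$. Its unit ball is compact for pointwise convergence and is closed under products and complex conjugation. Composition with a group homomorphism does not increase the norm, and the indicator of a coset has norm one.

The *coset ring* is the Boolean algebra generated by the cosets of all subgroups of $\Gamma$. By a *coset function* we mean a finite integer combination of indicators of cosets. Thus $\Lambda$ is in the coset ring if and only if $1_\Lambda$ is a coset function.

Now let $G$ be locally compact Abelian with dual $\Gamma$. The coset ring and $B(\Gamma)$ always refer to $\Gamma$ as a discrete group. If $f\in L_1(G)$, then $\|\hat f\|_B\le\|f\|_1$. An *invariant subspace* of $L_1(G)$ is a closed translation invariant subspace, that is, a closed ideal. By the *spectrum* of such a subspace $X$ we mean the open set
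$$\Lambda=\{\gamma\in\Gamma:\hat f(\gamma)\ne0\text{ for some }f\in X\}.$$
If $G$ is compact, $X$ is the closed span of $\Lambda$.

**Fact 1.3** [LRW]. *An invariant subspace has a bounded approximate identity if and only if its spectrum belongs to the coset ring.*

The next lemma lets us treat all groups at once. For compact $G$ one can take $k=1$.

**Lemma 1.4.** *Let $X$ be an invariant subspace with spectrum $\Lambda$ and let $E\subset\Gamma$ be finite. There is $k\ge0$ with $\int_Gk=1$ so that $E$ is orthonormal in $L_2(k\,dx)$ and $\gamma k\in X$ for every $\gamma\in E\cap\Lambda$.*

*Proof.* Choose a compact neighborhood $V$ of $1$ in $\Gamma$ so that $\gamma V\cap E=\{\gamma\}$ for $\gamma\in E$, and $\gamma V\subset\Lambda$ for $\gamma\in E\cap\Lambda$. Take a probability density $k$ with $\hat k$ supported in $V$, for instance a multiple of $|\check 1_W|^2$ for a small neighborhood $W$. This gives orthonormality. A function whose transform has compact support in $\Lambda$ belongs to $X$ [Rud, §7.2]. ∎

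Call $\Lambda\subset\Gamma$ a *quasi-Cohen set with constant* $\delta>0$ if there is $\varphi\in B(\Gamma)$ with
$$\|\varphi\|_B\le1,\qquad \varphi=0\text{ off }\Lambda,\qquad|\varphi|\ge\delta\text{ on }\Lambda.\tag{1.1}$$
For compact groups this notion, and in essence the next lemma, are from [KwP].

**Lemma 1.5.** *If $X$ is an invariant subspace and $\kappa(X)\le C$, then its spectrum $\Lambda$ is quasi-Cohen with constant $C^{-2}$.*

*Proof.* Let $\mathcal K$ be the set of nonnegative functions in the unit ball of $B(\Gamma)$ which vanish off $\Lambda$. It is convex and pointwise compact, and it contains $|\hat f|^2$ for every $f$ in the unit ball of $X$.

Fix distinct $\gamma_1,\dots,\gamma_n\in\Lambda$ and get $k$ from Lemma 1.4. Given $p_j\geq0$ with $\sum p_j=1$, define $v:\ell_2^n\to X$ and $u:X\to\ell_2^n$ by
$$va=k\sum_j a_j\gamma_j,\qquad uf=\big(\sqrt{p_j}\,\hat f(\gamma_j)\big)_{j=1}^n .$$
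Then $\|v\|\le1$ by the Cauchy–Schwarz inequality, and $uv$ is diagonal with entries $\sqrt{p_j}$. Hence $1=\pi_2(uv)\le C\|u\|$, which gives
$$\max_{\varphi\in\mathcal K}\sum_jp_j\varphi(\gamma_j)\ge C^{-2}.$$
By the minimax theorem, a single $\varphi\in\mathcal K$ has $\varphi(\gamma_j)\ge C^{-2}$ for all $j$. The compactness of $\mathcal K$ finishes the proof. ∎

## 2. Invariant copies of $L_1$.

Here is the main result.

**Theorem 2.1.** *Let $G$ be a locally compact Abelian group and let $X$ be an invariant subspace of $L_1(G)$ with spectrum $\Lambda$. The following are equivalent:*

1. *$X$ is an $\mathcal L_1$ space.*
2. *Every operator from $X$ into $\ell_2$ is absolutely summing.*
3. *Every operator from $X$ into $\ell_2$ is 2-summing.*
4. *$\Lambda$ belongs to the coset ring.*
5. *The sequence $0\to X\to L_1(G)\to L_1(G)/X\to0$ locally splits.*

**Corollary 2.2.** *An invariant subspace of $L_1(G)$ which is isomorphic to an $L_1$ space is complemented. If $G$ is compact, each of (1)–(5) is equivalent to $X$ being complemented.*

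The first assertion follows from (5), since an $L_1$ space is complemented in its bidual. If $G$ is compact and (4) holds, the multiplier $1_\Lambda$ is a projection onto $X$ of norm $\|1_\Lambda\|_B$. This norm can be controlled:

**Theorem 2.3.** *For each $C$ there is $M(C)$, independent of $G$, so that $\kappa(X)\le C$ implies $\|1_\Lambda\|_B\le M(C)$.*

We postpone the proof of Theorem 2.3 to the appendix. It gives no explicit value for $M(C)$.

*Proof of Theorem 2.1.* The implications $(5)\Rightarrow(1)\Rightarrow(2)\Rightarrow(3)$ were recalled in section 1. If (4) holds, let $(e_\alpha)$ be a bounded approximate identity for $X$. Send $f\in L_1(G)$ to the weak\* limit in $X^{**}$ of $f*e_\alpha$ along an ultrafilter refining the order filter. This extends the canonical embedding of $X$, and so gives (5).

It remains to prove $(3)\Rightarrow(4)$. A *word* in $\gamma_1,\gamma_2,\dots$ is a finite formal product $w=\prod\gamma_j^{\epsilon_j}$ with $\epsilon_j\in\{-1,0,1\}$. Its *length* is $\operatorname{len}w=\sum|\epsilon_j|$ and its *degree* is $\deg w=\sum\epsilon_j$. We also write $w$ for its value in $\Gamma$. Say that a finite or infinite sequence in $\Gamma$ is *escaping* for $\Lambda$ if none of its terms is in $\Lambda$, while every word in it of degree one and length greater than one is in $\Lambda$.

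**Lemma 2.4.** *If $\gamma_0,\dots,\gamma_n$ is escaping for the spectrum $\Lambda$ of $X$, then $L_1(G)/X$ has a subspace which is 2-isomorphic to $\ell_\infty^n$.*

**Proposition 2.5.** *A quasi-Cohen set which has no infinite escaping sequence belongs to the coset ring.*

Granting these, assume (3). Then $\Lambda$ is quasi-Cohen by Lemma 1.5. It has no infinite escaping sequence, by Lemma 2.4 and Corollary 1.2. So (4) holds. ∎

*Proof of Lemma 2.4.* A nonempty word $w$ of degree zero in $\gamma_1,\dots,\gamma_n$ is different from $1$, because $w\gamma_0\in\Lambda$ and $\gamma_0\notin\Lambda$. In particular, $\gamma_1,\dots,\gamma_n$ are distinct. Apply Lemma 1.4 to the set of all words in $\gamma_1,\dots,\gamma_n$, including the empty one, to get $k$.

For $|a_j|\le1$ and $z$ in the unit circle $\mathbb T$, consider the nonnegative function
$$R_z=\prod_{j=1}^n\big(1+\operatorname{Re}(za_j\gamma_j)\big)=\sum_wc_wz^{\deg w}w .$$
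The empty word has coefficient $1$, and the word $\gamma_j$ has coefficient $a_j/2$. Averaging over $z$ leaves only words of degree zero, so $\int_G\int_{\mathbb T}R_z\,k\,dz\,dx=1$. Therefore
$$f=2k\int_{\mathbb T}\bar zR_z\,dz=2k\sum_{\deg w=1}c_ww$$
has $\|f\|_1\le2$. Moreover $f-\sum a_j\gamma_jk\in X$. Thus $\sum a_j\gamma_jk$ has norm at most $2\max|a_j|$ in $L_1(G)/X$.

On the other hand, the contractive functional $g\mapsto\hat g(\gamma_j)$ vanishes on $X$ and takes the value $a_j$ at this sum. So the quotient norm is at least $\max|a_j|$. ∎

We turn to Proposition 2.5. Let $\varphi$ satisfy (1.1), and write $\varphi(\gamma)=\int\gamma g\,d\nu$, where $\nu$ is a probability measure and $|g|\le1$. Until the end of the proof, $\|\cdot\|$ is the norm of $L_2(\nu)$.

Let $S$ be the weak closure of the image of $\Gamma$ in $L_2(\nu)$. It is weakly compact and consists of functions bounded by one. Complex conjugation and multiplication by a fixed bounded function are weakly continuous. Hence $S$ is closed under conjugation and products. For $\chi\in S$, set
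$$\chi^\circ=\chi\,1_{\{|\chi|=1\}}.$$
This is the norm limit of $\chi|\chi|^{2j}$, so it belongs to $S$.

The function $\Phi(\chi)=\int\chi g\,d\nu$ is continuous on $S$, so its values lie in $\{0\}\cup\{|z|\ge\delta\}$. Let $F_0$ be the indicator of $\{\Phi\ne0\}$. It is continuous on $S$, it equals $1_\Lambda$ on $\Gamma$, and
$$F_0(\chi)=F_0(\psi)\quad\text{whenever}\quad|\Phi(\chi)-\Phi(\psi)|<\delta.\tag{2.1}$$
In particular this holds when $\|\chi-\psi\|<\delta$. Proposition 2.5 is therefore a consequence of the following two sublemmas.

**Sublemma 2.6.** *If $\Lambda$ has no infinite escaping sequence, then $F_0(\chi)=F_0(\chi^\circ)$ for all $\chi\in S$.*

*Proof.* Put $a_j=\Phi(\chi|\chi|^{2j})$, so that $a_j\to\Phi(\chi^\circ)$.

Suppose first that $F_0(\chi^\circ)=0$. There is then $l\geq1$ with $a_j=0$ for all $j\ge l$. Hence, for every $m$,
$$\int\chi\,\big[1-(1-|\chi|^{2l})^m\big]\,g\,d\nu=0 .$$
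The bracket tends boundedly to $1$ where $\chi\ne0$. So $a_0=0$, that is, $F_0(\chi)=0$.

Now suppose that $F_0(\chi^\circ)=1$ and $F_0(\chi)=0$. We construct an infinite escaping sequence. There is a last $j$ with $a_j=0$. After replacing $\chi$ by $\chi|\chi|^{2j}$, we have
$$F_0(\chi)=0,\qquad F_0(\chi|\chi|^{2i})=1\quad(i\ge1).\tag{2.2}$$
We choose $\gamma_1,\gamma_2,\dots$ in $\Gamma$ so that, for every word $w$ in $\gamma_1,\dots,\gamma_n$ and all integers $a,b\ge0$ with $\deg w+a-b=1$,
$$F_0(w\chi^a\bar\chi^b)=\begin{cases}0&\text{if }\operatorname{len}w+a+b=1,\\1&\text{otherwise.}\end{cases}\tag{2.3}$$
For $n=0$ this is (2.2). Given $\gamma_1,\dots,\gamma_n$, let $K$ consist of the functions $w\chi^a\bar\chi^b$ with $w$ a word in $\gamma_1,\dots,\gamma_n$ and $|a-b|\le n+2$. This is a finite union of norm convergent sequences. A bounded weakly convergent net converges uniformly on relatively norm compact sets. So there is $\gamma_{n+1}\in\Gamma$ with
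$$|\Phi(\gamma_{n+1}\theta)-\Phi(\chi\theta)|<\delta,\qquad|\Phi(\bar\gamma_{n+1}\theta)-\Phi(\bar\chi\theta)|<\delta\qquad(\theta\in K).$$
In any instance of (2.3) involving $\gamma_{n+1}$, we may by (2.1) replace $\gamma_{n+1}$ with $\chi$ without changing the value of $F_0$. This reduces that instance to an earlier one, and completes the induction. The case $a=b=0$ of (2.3) says that $(\gamma_n)$ is escaping. ∎

**Sublemma 2.7.** *Let $\mathcal F$ be the additive group of continuous functions $F:S\to\mathbb Z$ such that*

(i) *$F(\chi)=F(\psi)$ whenever $\|\chi-\psi\|<\delta$;*

(ii) *$F(\chi)=F(\chi^\circ)$ for all $\chi$.*

*Then every $F\in\mathcal F$ restricts to a coset function on $\Gamma$.*

*Proof.* For $\psi\in S$, let $(T_\psi F)(\chi)=F(\psi\chi)$. These operators commute. They preserve $\mathcal F$, because $|\psi|\le1$ and $(\psi\chi)^\circ=(\psi\chi^\circ)^\circ$. Put
$$m(F)=\inf\{\|\chi\|^2:F(\chi)\ne0\},\qquad\eta=\delta^2/64 .$$
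Thus $0\le m(F)\le1$ for $F\neq0$, and $m(0)=\infty$. Given $F\ne0$, we find $F'\in\mathcal F$ so that $F-F'$ is a coset function on $\Gamma$ and $m(F')\ge m(F)+\eta$. Finitely many such steps lead to the zero function, which proves the sublemma.

Write $m=m(F)$ and consider the nonempty weakly compact set
$$A=\{\chi\in S:F(\chi)\ne0,\ \|\chi\|^2\le m+\eta\}.$$
For $\theta\in A$, the condition $\operatorname{Re}\langle\chi,\theta\rangle>\|\theta\|^2-\eta$ defines a weak neighborhood of $\theta$ in $A$. On it,
$$\|\chi-\theta\|^2<\|\chi\|^2-\|\theta\|^2+2\eta\le3\eta .$$
So there are $\theta_1,\dots,\theta_r\in A$ such that every point of $A$ is within $\delta/4$ of one of them. The functions $h_i=|\theta_i^\circ|^2$ are indicators belonging to $S$, with $\theta_ih_i=\theta_i^\circ$ and $\|h_i\|^2\le m+\eta$. Define
$$F'=\prod_{i=1}^r(I-T_{h_i})F .$$

The difference $F-F'$ is a signed sum of functions $T_hF$, where $h$ is a nonempty product of the $h_i$. Fix such an $h$, and let $H$ be the subgroup of those $\gamma\in\Gamma$ for which $T_\gamma T_hF=T_hF$. If $F(\gamma h)\ne0$, then $\gamma h\in A$. If $\gamma h$ and $\gamma'h$ are within $\delta/4$ of the same $\theta_i$, then $T_{\gamma h}F=T_{\gamma'h}F$ by (i), so $\gamma'\in\gamma H$. Hence $T_hF$ is constant on the cosets of $H$ and is nonzero on at most $r$ of them. Thus $F-F'$ is a coset function on $\Gamma$.

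Finally, suppose that $F'(\chi)\ne0$ and $\|\chi\|^2\le m+\eta$. Then $F(\chi h)\ne0$ for some product $h$ of the $h_i$, possibly the empty one. So $\chi h\in A$, and $\|\chi h-\theta_i\|\le\delta/4$ for some $i$. By (ii), also $F(\theta_ih_i)\ne0$. The definition of $m$ now gives
$$\|\chi-\chi h\|^2=\|\chi\|^2-\|\chi h\|^2\le\eta,\qquad\|\theta_i-\theta_ih_i\|^2=\|\theta_i\|^2-\|\theta_ih_i\|^2\le\eta .$$
It follows that $\|\chi-\theta_ih_i\|\le\delta/2$. Multiplying by $1-h_i$, we get $\|\chi-\chi h_i\|\le\delta/2$. By (i), $F'(\chi)=(T_{h_i}F')(\chi)$. But $T_{h_i}F'=0$ because $T_{h_i}$ is idempotent. This contradiction shows that $m(F')\ge m+\eta$. ∎

The proofs of Proposition 2.5 and Theorem 2.1 are now complete.

**Remark 2.8.** One cannot add GL-*l.u.st.* to the list in Theorem 2.1, since the span of an infinite Sidon set is a Hilbert space. It can be added when $\Lambda$ is quasi-Cohen. Indeed, by [Joh, Corollary 2.2], the quotient of $L_1(G)$ by a subspace with GL-*l.u.st.* does not contain $\ell_\infty^n$'s uniformly. Now apply Lemma 2.4 and Proposition 2.5.

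## 3. A natural example.

Without commutativity the answer to Bourgain's question changes.

**Theorem 3.1.** *If $G$ is a compact connected non-Abelian group, then $L_1(G)$ has a closed left invariant subspace which is isomorphic to $L_1[0,1]$ and is not complemented.*

Write $m$ for the Haar probability measure, and let $R_sf(x)=f(xs)$. Say that a finite set $D\subset G$ has a *spectral gap* if, for some $c>0$,
$$\sum_{s\in D}\|f-R_sf\|_2^2\ge c\,\Big\|f-\int f\Big\|_2^2\qquad(f\in L_2(G)).\tag{3.1}$$

**Proposition 3.2.** *Let $K_1,K_2$ be finite subgroups of an infinite compact metrizable group $G$ such that $D=K_1\cup K_2$ has a spectral gap. Let $Y_i$ be the space of right $K_i$-invariant functions in $L_1(G)$. Then $X=Y_1+Y_2$ is closed, left invariant, isomorphic to $L_1[0,1]$, and not complemented.*

*Proof.* We use the standard passage from (3.1) to an $L_1$ inequality. For an indicator $f$, (3.1) reads
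$$\sum_{s\in D}\|f-R_sf\|_1\ge\frac c2\iint|f(x)-f(y)|\,dm(x)\,dm(y).$$
Integration over level sets extends this to all real $f\in L_1(G)$. For complex $f$ we get
$$\sum_{s\in D}\|f-R_sf\|_1\ge\frac c4\Big\|f-\int f\Big\|_1.\tag{3.2}$$

Let $Y_1^0$ consist of the mean zero functions in $Y_1$, and take $f\in Y_1^0$ and $g\in Y_2$. Then $f-R_sf$ vanishes for $s\in K_1$, and equals $(f+g)-R_s(f+g)$ for $s\in K_2$. By (3.2),
$$\|f\|_1\le 8c^{-1}|K_2|\,\|f+g\|_1.$$
Since $Y_2$ contains the constants, $X$ is the topological direct sum $Y_1^0\oplus Y_2$. Each $Y_i=L_1(G/K_i)$ is isometric to $L_1[0,1]$, which is isomorphic to its hyperplanes and to its square. So $X$ is closed and isomorphic to $L_1[0,1]$. Left invariance is clear.

Suppose that $X$ is complemented. Then there is an operator $T$ on $L_1(G)$ with $Tf=f-\int f$ on $Y_1$ and $T=0$ on $Y_2$. Averaging preserves these identities, so we may assume that $T$ commutes with left translations. By Wendel's theorem [Wen], $Tf=f*\mu$ for a measure $\mu$. Let $m_i$ be the uniform probability on $K_i$. Since $f*m_i\in Y_i$ for every $f$, we obtain
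$$m_1*\mu=m_1-m,\qquad m_2*\mu=0 .$$
Convolution with a finitely supported probability does not change the number $\sum_x\mu(\{x\})$. As $m$ has no atoms, the first identity says that this number is $1$. The second says that it is $0$. ∎

Spectral gaps are provided by the following theorem, which for $SU(2)$ goes back to [BG].

**Fact 3.3** [BS, Theorem 1.2]. *Let $G$ be a compact connected simple Lie group, and fix a basis of its Lie algebra. If a finite symmetric set $D$ generates a dense subgroup, and the matrices $\operatorname{Ad}s$, $s\in D$, have algebraic entries, then $D$ has a spectral gap.*

This already verifies the example in the introduction. A proper closed subgroup of $SO(3)$ either preserves a line or has no element of order six, so the two rotations generate a dense subgroup.

*Proof of Theorem 3.1.* By the Peter–Weyl theorem and the structure of compact Lie groups, $G$ has a quotient $G'$ which is a connected simple Lie group with trivial center. Since $L_1(G')$ is a left invariant subspace of $L_1(G)$, we may assume that $G=G'$. Then $G$ is the identity component of $\operatorname{Aut}\mathfrak g$, where $\mathfrak g$ is its Lie algebra. Fix a basis of $\mathfrak g$ with rational structure constants.

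Elements of finite order are dense in $G$, since every element lies in a torus. For each $n$, the set $\{s\in\operatorname{Aut}\mathfrak g:s^n=1\}$ is a real algebraic set defined over $\mathbb Q$. By Tarski's transfer principle, its points with algebraic coordinates are dense in it. Hence the elements of finite order with algebraic entries are dense in $G$.

The pairs which generate a dense subgroup form a nonempty open subset of $G\times G$ [Fie]. So we can choose such a pair $s_1,s_2$ of finite order and with algebraic entries. Fact 3.3 and Proposition 3.2 apply to $K_i=\langle s_i\rangle$. ∎

## 4. Longer resolutions.

The *flat dimension* $\operatorname{fd}X$ is the least $n$ for which there is an exact sequence $0\to F_n\to\dots\to F_0\to X\to0$ in which every $F_i$ is an $\mathcal L_1$ space. The projective dimension is defined in the same way with spaces $\ell_1(I)$, and is at least $\operatorname{fd}X$.

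Recall that $\operatorname{Ext}^n(X,Y)$ can be computed from a projective resolution of $X$ or from an injective resolution of $Y$; see [CCG]. The dual of a projective resolution is an injective one, so
$$\operatorname{Ext}^n(X,Y^*)\cong\operatorname{Ext}^n(Y,X^*).\tag{4.1}$$
These groups vanish for $n\geq1$ when $X$ is an $\mathcal L_1$ space, since $X^*$ is then injective. By dimension shifting, they vanish whenever $n>\operatorname{fd}X$.

**Theorem 4.1.** *For each $n\ge1$ there is a separable space $X_n$, of flat and projective dimension exactly $n$, such that $\operatorname{Ext}^n(Y,X_n^*)\ne0$ whenever $Y$ contains $\ell_\infty^k$'s uniformly.*

**Theorem 4.2.** *If $X$ contains uniformly complemented $\ell_2^k$'s, then $\operatorname{Ext}^n(X,\ell_2)\ne0$ for every $n\geq1$.*

**Corollary 4.3.** *The space $c_0$, and all infinite dimensional spaces $C(K)$ and $L_p(\mu)$ with $1<p\le\infty$, have infinite flat dimension.*

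For Theorem 4.1 we need a vector valued version of (3.2), whose constant does not depend on a prescribed finite dimensional range. In the scalar case the next lemma is the familiar reason why expanders embed badly into $L_1$ [LLR]. All tensor products of Banach spaces below are projective.

**Lemma 4.4.** *Given $d\geq1$ and $\epsilon>0$, there are finite dimensional $\ell_1$ spaces $A,L$ and an operator $J:A\to L$ with $\|J\|\le4$ so that*

(i) *$\|t\|\le10\|(J\otimes I)t\|$ for all $t\in A\otimes E$, whenever $\dim E\le d$;*

(ii) *$\|(J\otimes I)t\|\le\epsilon$ for some $k$ and some unit vector $t\in A\otimes\ell_\infty^k$.*

*Proof.* Take a connected regular graph with vertex set $V$ whose averaging operator $T$ has norm $\lambda\le1/(2d)$ on the mean zero functions in $L_2(V)$. There are arbitrarily large such graphs of a fixed degree [LPS]. Use the uniform probability on the vertices and on the oriented edges.

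Let $A$ be the space of mean zero functions on $V$, normed by the $L_1$ norm with one fixed vertex omitted. It is an $\ell_1$ space. The space $A\otimes E$ consists of the mean zero $E$-valued functions, and $\|f\|_{A\otimes E}\le\|f\|_1\le2\|f\|_{A\otimes E}$. Let $L$ be the $L_1$ space of the oriented edges, and put $Jf(x,y)=f(x)-f(y)$, also for vector valued $f$. The level set argument used for (3.2) gives, for real $g$,
$$\|g-\mathbb Eg\|_1\le(1-\lambda)^{-1}\|Jg\|_1\le2\|Jg\|_1.$$

Let $f:V\to E$ have mean zero and put $g(x)=\|f(x)\|$. Choose $\phi(x)$ in the unit ball of $E^*$ norming $f(x)$, and let $\psi=T\phi-\mathbb E\phi$. Then $\|\psi\|_\infty\le2$. Expansion in an Auerbach basis shows that $\|\psi\|_1\le d\lambda\le\frac12$. Therefore
$$\begin{aligned}\|f\|_1&=\mathbb E\langle\phi,f-Tf\rangle+\mathbb E\langle\psi,f\rangle\\&\le\|Jf\|_1+\|\psi\|_1\,\mathbb Eg+2\|g-\mathbb Eg\|_1\le5\|Jf\|_1+\tfrac12\|f\|_1 .\end{aligned}$$
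This proves (i).

For (ii), embed the graph isometrically into $\ell_\infty(V)$ by a mean zero map $f$. Then $\|Jf\|_1=1$, while $\|f\|_1$ is at least half the average distance between vertices. That average tends to infinity with $|V|$, since the degree is fixed. ∎

*Proof of Theorem 4.1.* For each integer $m\ge1$ we construct complexes $C^k_m$ of finite dimensional $\ell_1$ spaces, resolving finite dimensional spaces $B^k_m$. Start with $C^0_m=B^0_m=\mathbb C$. Given these for $k-1$, apply Lemma 4.4 with $d=\dim B_m^{k-1}$ and $\epsilon=1/m$, obtaining $J_k:A_k\to L_k$ and $t_k$, which depend on $m$. Let $C^k_m$ be the mapping cone of
$$I\otimes J_k:C^{k-1}_m\otimes A_k\to C^{k-1}_m\otimes L_k,$$
and let $B^k_m$ be the cokernel of $B^{k-1}_m\otimes A_k\to B^{k-1}_m\otimes L_k$.

We claim that the $\ell_1$ sum over $m$ of the $C^k_m$ is a resolution of the $\ell_1$ sum of the $B^k_m$. The differentials are uniformly bounded. By the open mapping theorem, the claim for $k-1$ means that cycles have preimages with bounds independent of $m$. Tensoring with finite dimensional $\ell_1$ spaces preserves these bounds. So, after summing over $m$, the maps $I\otimes J_k$ form a chain map between two resolutions. By Lemma 4.4(i), it induces an isomorphic embedding of the resolved spaces. Its cone therefore resolves the cokernel, which is the claim for $k$.

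For $k=n$ we obtain a projective resolution
$$0\to P_n\xrightarrow{\ \partial\ }P_{n-1}\to\dots\to P_0\to X_n\to0 .$$
The $m$-th summand of $P_n$ is $A_1\otimes\dots\otimes A_n$, and $\partial$ has on it the $n$ components $\pm I\otimes\dots\otimes J_k\otimes\dots\otimes I$. Regard $t=t_1\otimes\dots\otimes t_n$ as an element of $P_n\otimes\ell_\infty^M$, where $\ell_\infty^M$ is indexed by the product of the index sets. Then $\|t\|=1$ and $\|(\partial\otimes I)t\|\le n/m$.

If $Y$ contains $\ell_\infty^k$'s uniformly, it follows that $\partial\otimes I_Y$, which acts between spaces $\ell_1(Y)$, is not bounded below. Its adjoint $L(P_{n-1},Y^*)\to L(P_n,Y^*)$ is then not onto. That is, $\operatorname{Ext}^n(X_n,Y^*)\ne0$. So $\operatorname{fd}X_n\ge n$, and (4.1) gives the remaining assertion. ∎

*Proof of Theorem 4.2.* We splice $n$ vector valued Kalton–Peck extensions [KPec], one for each variable of $H=\ell_2(\mathbb N^n)$. They are most easily described by interpolation, as in [RW]. Single out the $i$-th variable to write $H=\ell_2(K)$. Let $Z_i$ be the space of pairs
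$$\big(f'(\tfrac12)/\log2,\ f(\tfrac12)\big),$$
with the quotient norm, where $f$ ranges over Calderón's space of bounded analytic functions for the couple $(\ell_1(K),\ell_\infty(K))$. If $f(\frac12)=0$, we can divide $f$ by a conformal map of the strip onto the disc which vanishes at $\frac12$. Hence $y\mapsto(y,0)$ and $(y,x)\mapsto x$ make $0\to H\to Z_i\to H\to0$ exact. Splicing gives an exact sequence
$$0\to H\to Z_n\to\dots\to Z_1\to H\to0,\tag{4.2}$$
whose inner maps are $(y,x)\mapsto(x,0)$.

Fix $N$. For $0\le l\le N$, let $V_l$ be the set of vectors $2^{-l/2}\sum_{j\in I}\pm e_j$ in $\ell_2$, where $I$ is a dyadic interval of length $2^l$ in $\{1,\dots,2^N\}$. Write $l(v)=l$ for $v\in V_l$. Put $V=\bigcup_l V_l$ and $R=V\setminus V_0$. For $v_1,\dots,v_n\in V$, let $\mathbf v=v_1\otimes\dots\otimes v_n\in H$. The function $f(z)=2^{l(v_i)(z-1/2)}\mathbf v$ shows that
$$\|(l(v_i)\mathbf v,\mathbf v)\|_{Z_i}\le1 .$$

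Each $v\in V_l$ with $l\geq1$ splits into its two halves as $v=(v'+v'')/\sqrt2$, with $v',v''\in V_{l-1}$. Writing $[v]$ for basis vectors, define
$$d:\ell_1(R)\to\ell_1(V),\qquad d[v]=[v]-([v']+[v''])/\sqrt2 .$$
Let $P$ be the $n$-th tensor power of this two term complex. Thus $P_k$ is the $\ell_1$ sum of spaces $P_S$ over the $k$-element sets $S\subset\{1,\dots,n\}$. The basis of $P_S$ consists of the tuples $(v_1,\dots,v_n)\in V^n$ with $v_i\in R$ for $i\in S$. On $P_S$,
$$\partial=\sum_{i\in S}(-1)^{|\{j\in S:\,j>i\}|}d_i,$$
where $d_i:P_S\to P_{S\setminus\{i\}}$ applies $d$ in the $i$-th place. Augment $P$ by the map $P_0\to H$ which sends a tuple to $\mathbf v$.

For $k<n$, define $u_k:P_k\to Z_{k+1}$ by sending a tuple in $P_{\{1,\dots,k\}}$ to $(l(v_{k+1})\mathbf v,\mathbf v)$, and the other summands to zero. Let $u_n:P_n\to H$ send a tuple to $\mathbf v$. These contractions form a chain map from $P$ to (4.2). Indeed, $u_k\partial$ sends a tuple in $P_{\{1,\dots,k+1\}}$ to $(\mathbf v,0)$, because
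$$l(v)v-\big(l(v')v'+l(v'')v''\big)/\sqrt2=v .$$
It vanishes on $P_{\{1,\dots,k,i\}}$ for $i>k+1$, because the formula for $u_k$ is linear in $v_i$. It vanishes trivially on the remaining summands.

Assume that $\operatorname{Ext}^n(X,H)=0$, and fix a projective resolution $Q$ of $X$. By hypothesis, the inclusion into $H$ of the span of the vectors $\mathbf v$ factors through $X$ with bounds independent of $N$. Lift the two factors to chain maps $\alpha$ from $P$ to $Q$ and $\beta$ from $Q$ to (4.2). Since $P$ consists of projective spaces and (4.2) is exact, $u$ is homotopic to $\beta\alpha$. By assumption, the cocycle $\beta_n:Q_n\to H$ is a coboundary. Consequently
$$u_n=b\,\partial\quad\text{for some }b:P_{n-1}\to H.$$
Each step uses only the lifting property of $\ell_1$ spaces and the open mapping theorem for maps which do not depend on $N$. So $\|b\|\le C$, with $C$ independent of $N$.

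Let $a_l$ be the average of $[v]\otimes v$ over $v\in V_l$. Averaging over the independent signs of the two halves gives $(d\otimes I)a_l=a_l-a_{l-1}$. Hence $t=N^{-1}\sum_{l=1}^Na_l\in\ell_1(R)\otimes\ell_2$ satisfies
$$\|t\|\le1,\qquad\|(d\otimes I)t\|\le2/N.$$
Regard $\tau=t^{\otimes n}$ as an element of $P_n\otimes H$, and pair $H$ with itself bilinearly. Since each $\mathbf v$ is a real unit vector,
$$1=\langle u_n,\tau\rangle=\langle b,(\partial\otimes I)\tau\rangle\le2nC/N .$$
This is false for large $N$. ∎

## 5. Appendix.

We deduce Theorem 2.3 from Proposition 2.5 by a limiting argument. Let $\Gamma=\prod_n\Gamma_n$ be a product of Abelian groups, taken with the discrete topology. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$; "most $n$" refers to $\mathcal U$.

Call $f:\Gamma\to\mathbb Z$ *internal* if $f(\gamma)=\lim_{\mathcal U}f_n(\gamma_n)$ for a uniformly bounded sequence $f_n:\Gamma_n\to\mathbb Z$. Two sequences which represent the same $f$ agree for most $n$, since otherwise we could choose coordinates $\gamma_n$ at which they differ. Internal functions are preserved by sums, products, translations $T_\sigma f(\gamma)=f(\sigma\gamma)$, and the operation $f\mapsto1_{\{f\ne0\}}$.

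**Lemma 5.1.** *If a coset function $f$ is internal, represented by $(f_n)$, then $\lim_{\mathcal U}\|f_n\|_B<\infty$.*

*Proof.* Write $f=g_1+\dots+g_r$, where $g_i$ is an integer combination of indicators of finitely many cosets of one subgroup $H_i$, and $r$ is as small as possible. We use induction on $r$, the case $r=0$ being trivial.

Say that $H\preceq H'$ if $H\cap H'$ has finite index in $H$. This relation is transitive. For $i\ne j$ we cannot have both $H_i\preceq H_j$ and $H_j\preceq H_i$, since then $g_i+g_j$ could be written using $H_i\cap H_j$ alone. So we may assume that $H_1$ is minimal, and then every $H_i$ with $i\ge2$ has infinite image in $\Gamma/H_1$.

Choose $\alpha_i,\beta_i\in H_i$, $2\le i\le r$, so that the functions $T_\sigma g_1$ have pairwise disjoint supports as $\sigma$ runs over the $4^{r-1}$ subproducts of these elements. They can be chosen one at a time, because each step excludes only finitely many cosets of $H_1$. The function
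$$p=\prod_{i\ge2}(I-T_{\alpha_i})f=\prod_{i\ge2}(I-T_{\alpha_i})g_1$$
is internal, and so is the function $q$ defined in the same way from the $\beta_i$. By disjointness, $g_1=p\,1_{\{q\ne0\}}$. Thus $g_1$ is internal, represented by $(g_{1,n})$, say.

Let $H$ and $K_n$ be the groups of translations which fix $g_1$ and $g_{1,n}$, respectively. By the uniqueness of representing sequences, $\gamma\in H$ if and only if $\gamma_n\in K_n$ for most $n$. Since $H\supset H_1$, we can write $g_1=\sum_{j=1}^sc_j1_{\sigma_jH}$. Uniqueness again gives
$$g_{1,n}=\sum_{j=1}^sc_j1_{\sigma_{j,n}K_n}\quad\text{for most }n.$$
So $\lim_{\mathcal U}\|g_{1,n}\|_B\le\sum|c_j|$. The induction hypothesis applies to $f-g_1$. ∎

*Proof of Theorem 2.3.* Suppose that there are invariant subspaces $X_n\subset L_1(G_n)$ with $\kappa(X_n)\le C$ whose spectra $\Lambda_n\subset\Gamma_n$ satisfy $\|1_{\Lambda_n}\|_B\to\infty$. Let $\Lambda$ be the set of $\gamma\in\prod\Gamma_n$ with $\gamma_n\in\Lambda_n$ for most $n$.

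Lemma 1.5 provides functions $\varphi_n$ satisfying (1.1) for $\Lambda_n$, with $\delta=C^{-2}$. The pointwise limit $\varphi(\gamma)=\lim_{\mathcal U}\varphi_n(\gamma_n)$ shows that $\Lambda$ is quasi-Cohen.

Being an escaping sequence with $N(C)+1$ terms amounts to finitely many conditions. Such a sequence for $\Lambda$ would therefore give one for most $\Lambda_n$, contrary to Lemma 2.4 and Corollary 1.2. By Proposition 2.5, the internal function $1_\Lambda$ is a coset function. This contradicts Lemma 5.1. ∎
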